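# Balanced codings of toral translations with linear complexity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d$, almost every translation of $\mathbb T^d$ has a natural coding that is balanced on all factors and has the least possible complexity, $dn+1$. The codings come from a continued fraction algorithm with negative second Lyapunov exponent. If complexity $O(n)$ is allowed, every minimal translation has such a coding. On any alphabet, every frequency vector is realized by a 3-balanced word of linear complexity.

## 1. Introduction

Sturmian words have complexity $n+1$, are balanced, and code all irrational rotations of the circle. Since the work of Rauzy [Ra] and Arnoux–Rauzy [AR], a central problem has been to obtain these properties together in higher dimension.

Throughout, $d\ge1$, $r=d+1$ and $A=\{0,\dots,d\}$. The complexity $p(n)$ of a word or subshift is its number of factors of length $n$. A word is *$C$-balanced* if the numbers of occurrences of a letter in two factors of equal length differ by at most $C$. The *discrepancy* of $u\in A^{\mathbb N}$ with respect to a probability vector $f$ is $\sup_{n,a}\big||u_0\cdots u_{n-1}|_a-nf_a\big|$.

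**Definition.** A minimal subshift $(X,S)$, $X\subset A^{\mathbb Z}$, is a *balanced natural coding* of the minimal translation by $\alpha$ on $\mathbb T^d$ if there are a continuous map $\varphi:X\to\mathbb R^d$ and vectors $t_a\in\alpha+\mathbb Z^d$ such that:

- **(N1)** $\varphi(S\omega)=\varphi(\omega)+t_{\omega_0}$.
- **(N2)** Almost every point of $\mathbb T^d$ has exactly one preimage under $\bar\varphi=\varphi\bmod\mathbb Z^d$.
- **(N3)** For every cylinder $[w]$, the set $R_w=\varphi([w])$ is the closure of its interior and has null boundary.
- **(N4)** For every factor $w$ there are $\mu_w,C_w$ such that $w$ occurs in every factor $v$ a number of times within $C_w$ of $\mu_w|v|$.

Such an $X$ is uniquely ergodic and measurably isomorphic to the translation. The translation is an exchange of the $d+1$ pieces $R_a$ of a compact fundamental domain, and all the $R_w$ are bounded remainder sets. Necessarily $p(n)\ge dn+1$ [BB, Ti2].

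### Previous results

- Delecroix, Hejda and Steiner [DHS] proved that almost all ternary Brun words and almost all Arnoux–Rauzy words are balanced. For $d\ge2$ the Arnoux–Rauzy frequency vectors form a null set.
- Cassaigne, Labbé and Leroy [CLL] obtained balanced words of complexity $2n+1$ for almost every frequency vector on three letters. They state as open the problem of finding an algorithm that does the same on larger alphabets.
- Berthé, Steiner and Thuswaldner [BST2] and Pytheas Fogg and Noûs [PN] obtained natural codings of complexity $2n+1$ for almost every translation of $\mathbb T^2$. In [BST2] these are shown to be balanced on factors, and codings balanced on factors are also given for almost every translation of $\mathbb T^3$. The method needs an algorithm with negative second Lyapunov exponent. Experiments indicate that the classical algorithms lose this property in high dimension [BST1].
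- For every frequency vector there is a word of discrepancy at most $1-\frac1{2d}$, and this constant is optimal (Meijer [Me], Tijdeman [Ti1]). Tijdeman's words are natural codings, but their complexity has order $n^d$ [BCCSY]. Berthé and Labbé [BL] asked for uniformly balanced words of linear complexity with arbitrary prescribed frequencies.

### New results

**Theorem A.** *For every $d$, almost every translation of $\mathbb T^d$ has a balanced natural coding of complexity exactly $dn+1$. Almost every probability vector on $A$ is the frequency vector of such a coding. These codings are generated by a continued fraction algorithm with countably many full branches, positive unimodular matrices and negative second Lyapunov exponent.*

**Theorem B.** *For every $d$ there is $C_d$ such that every minimal translation of $\mathbb T^d$ has a balanced natural coding with $p(n)\le C_d\,n$ for all $n\ge1$.*

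**Theorem C.** *For every $d$ and $\varepsilon>0$ there is $C$ such that, for every probability vector $f$ on $A$, some word has discrepancy at most $1-\frac1{2d}+\varepsilon$ and complexity $p(n)\le Cn$ for all $n\ge1$. For $\varepsilon<\frac1{2d}$ this word is 3-balanced.*

Theorem A answers the question of [CLL], with a multiplicative algorithm. Theorem B is new already for $d=2$. Theorem C solves the problem of [BL]. We also extend to all $d$ a theorem proved for $d=2$ by Chaika, Damanik, Fillman and Gohlke [CDFG], who asked whether it holds for larger $d$.

**Corollary D.** *For every $d$ and almost every $\alpha\in\mathbb T^d$, every real continuous function on $\mathbb T^d$ is a uniform limit of measurable, finitely valued functions $g$ with the following property. For almost every $t$, the Schrödinger operator on $\ell^2(\mathbb Z)$ with potential $g(t+n\alpha)$ has Cantor spectrum of measure zero.*

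For Theorem A we alternate two kinds of steps. Rauzy induction of a circle rotation with marked points is defined almost everywhere and increases errors by at most a bounded factor. Arnoux–Rauzy steps contract errors, but are available only on part of the simplex. The two kinds preserve a common class of words of complexity $dn+1$. Theorems B and C use a separate construction, by induction on the dimension.

## 2. Notation and a criterion for natural codings

Write $\ell(w)\in\mathbb N^A$ for the Parikh vector of a word $w$, and $|v|$ for the sum of the coordinates of $v\in\mathbb R^A$. A vector is *irrational* if its coordinates are positive and rationally independent.

A substitution $\sigma$ has matrix $M_\sigma$ with columns $\ell(\sigma(b))$, and $|\sigma|=\max_b|\sigma(b)|$. It is *positive* or *unimodular* if $M_\sigma$ is, and *left proper* if all $\sigma(b)$ begin with the same letter.

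For a nonzero $\lambda\ge0$, define the seminorm $\|v\|_\lambda=\min_{t\in\mathbb R}\|v-t\lambda\|_1$. If $\lambda_a$ is a largest coordinate of $\lambda$, then
$$\Big\|v-\frac{|v|}{|\lambda|}\lambda\Big\|_1\le2\|v\|_\lambda,\qquad \Big|v_j-v_a\frac{\lambda_j}{\lambda_a}\Big|\le\|v\|_\lambda. \tag{1}$$
Let $D(w,\lambda)$ be the supremum of $\|\ell(p)\|_\lambda$ over the prefixes $p$ of $w$. Put
$$D(\sigma,\lambda)=\max_bD(\sigma(b),\lambda),\qquad \rho(\sigma,\lambda)=\max_b\|\ell(\sigma(b))\|_\lambda .$$
If $\lambda=M_\sigma\lambda'$, then $\|M_\sigma v\|_\lambda\le\rho(\sigma,\lambda)\|v\|_{\lambda'}$. Hence
$$\rho(\sigma\sigma',\lambda)\le\rho(\sigma,\lambda)\rho(\sigma',\lambda'),\qquad D(\sigma(w),\lambda)\le D(\sigma,\lambda)+\rho(\sigma,\lambda)D(w,\lambda'). \tag{2}$$

Given a minimal translation, represent $\alpha$ in $(0,1)^d$, sort its coordinates, and replace them by their successive differences. This applies one of finitely many automorphisms of $\mathbb T^d$, and automorphisms preserve (N1)–(N4). So we may assume that
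$$f=(1-\alpha_1-\dots-\alpha_d,\ \alpha_1,\dots,\alpha_d)$$
is an irrational probability vector.

An *expansion* of $f$ is a sequence $(\sigma_k)_{k\ge0}$ of positive, unimodular, left proper substitutions such that all vectors $\lambda^{(k)}=M_{[0,k)}^{-1}f$ are positive. Here $M_{[0,k)}$ is the matrix of $\sigma_{[0,k)}=\sigma_0\cdots\sigma_{k-1}$. An expansion determines uniformly recurrent words $u^{(k)}=\sigma_k(u^{(k+1)})$.

The word $u=u^{(0)}$ is a concatenation of *$k$-tiles* $\sigma_{[0,k)}(b)$. Their lengths $h_b^{(k)}$ tend to infinity and satisfy $\sum_b\lambda_b^{(k)}h_b^{(k)}=1$. By (2),
$$D(u,f)\le D(\sigma_0,f)+\sum_{k\ge1}\rho(\sigma_{[0,k)},f)\,D(\sigma_k,\lambda^{(k)}). \tag{3}$$

Define $x(v)=|v|\alpha-(v_1,\dots,v_d)$ and $x_k=x\circ M_{[0,k)}$. The map $v\mapsto(|M_{[0,k)}v|,x_k(v))$ has determinant $\pm1$ and sends $\lambda^{(k)}$ to $(1,0)$. Therefore
$$\ker x_k=\mathbb R\lambda^{(k)},\qquad \big|\det(x_k(e_j))_{j\ne a}\big|=\lambda^{(k)}_a. \tag{4}$$

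The following criterion is a multiscale form of the inner point criteria of [Ak, AM].

**Proposition 1.** *Suppose $D(u,f)<\infty$. Suppose there is $c>0$ such that, for infinitely many $k$, some letter $a$ and some bounded open $Q\subset\mathbb R^d$ satisfy $h^{(k)}_a\operatorname{vol}Q\ge c$ and*

$(*)$ *every $q\in\mathbb Z^A$ with $x_k(q)\in Q$ and $|M_{[0,k)}q|$ sufficiently large equals $\ell(p)$ for some prefix $pa$ of $u^{(k)}$.*

*Then the subshift $X$ generated by $u$ is a balanced natural coding of the translation by $\alpha$.*

*Proof.* Extend $u$ to a point of $X$ and put $t_b=x(e_b)$. The sums $t_{u_0}+\dots+t_{u_{n-1}}$ are bounded. The Gottschalk–Hedlund theorem gives a continuous $\varphi$ satisfying (N1), with $\varphi(u)=0$. The map $\bar\varphi$ is onto by minimality.

*(N2).* Let $U$ be the set of points of $\mathbb T^d$ all of whose preimages have the same letter at position $0$. It is open, since its complement is the union of the compact sets $\bar\varphi[b]\cap\bar\varphi[b']$, $b\ne b'$. Take $k,a,Q$ as in the hypothesis and put $h=h_a^{(k)}$.

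Suppose $\bar\varphi(\omega)\in Q+i\alpha$ with $0\le i<h$. Write $\omega=\lim S^{n_m}u$ with $n_m\to\infty$. For large $m$ there is $v\in\mathbb Z^A$ with $|v|=n_m-i$ and $x(v)\in Q$. By $(*)$, a $k$-tile of type $a$ starts at position $n_m-i$. This determines $\omega_0$. Hence $Q+i\alpha$ projects into $U$.

The map $(y,i)\mapsto y+i\alpha \bmod \mathbb Z^d$ is injective on $Q\times\{0,\dots,h-1\}$. Otherwise $Q$ contains points $y$ and $y+x(e)$, with $e\in\mathbb Z^A\setminus\{0\}$ and $-h<|e|<h$. By Kronecker's theorem there are $v$ with $|v|$ arbitrarily large and $x(v),x(v+e)\in Q$. Then $(*)$ gives two distinct $k$-tiles that overlap, which is impossible.

So the set of $t$ with $t+i\alpha\in U$ for all $0\le i<h/2$ has measure at least $c/2$. Let $h\to\infty$. By ergodicity, $U$ has full measure. So does $G=\bigcap_{n\in\mathbb Z}(U+n\alpha)$, and each point of $G$ has one preimage.

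*(N3).* Let $\omega\in[w]$ with $\bar\varphi(\omega)\in G$. If $y$ is close to $\varphi(\omega)$, then by compactness any preimage $\omega'$ of $y\bmod\mathbb Z^d$ is close to $\omega$. Thus $\omega'\in[w]$, and the small integer vector $\varphi(\omega')-y$ is zero. So $\varphi(\omega)$ is interior to $R_w$. Such $\omega$ are dense in $[w]$, and $\partial R_w$ projects into the complement of $G$.

*(N4).* For large $k$, the $k$-tiles have a common prefix of length $|w|$. The number of occurrences of $w$ starting in a $k$-tile then depends only on its type. Since $M_{[0,k)}$ is invertible, there is a linear form $\Lambda$ such that $w$ occurs $\Lambda(\ell(p))+O(1)=\Lambda(f)|p|+O(1)$ times in each prefix $p$ of $u$. Taking differences gives (N4). ∎

## 3. Complexity $dn+1$ for almost every translation

### 3.1 Interval exchanges

We recall standard facts; see [Yo]. A *permutation* $\pi$ is an irreducible pair of orders on $A$, called top and bottom. With an irrational $\lambda$ it defines an interval exchange $T$. The intervals $I_b$, of lengths $\lambda_b$, lie in top order, and their images $TI_b$ lie in bottom order. By Keane's theorem, $T$ is minimal, and no forward orbit of an interior bottom cut point contains an interior top cut point.

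A step of Rauzy induction shortens the domain to its largest interior cut point, top or bottom, and takes the first return map. The steps trace a path in a finite strongly connected graph, the Rauzy diagram.

A finite path $\gamma$ has a unimodular substitution, also written $\gamma$, whose images are the itineraries of the induced intervals until their first return. An irrational $\lambda$ follows $\gamma$ exactly when $M_\gamma^{-1}\lambda>0$, and this is then the induced length vector. Each step at most doubles $|\gamma|$. Along the path of an irrational $\lambda$, the length of the domain tends to zero and the matrix eventually becomes positive.

Let $\mathbb P$ be normalized Lebesgue measure on the simplex $\Delta$ of probability vectors. Write $\sigma E$ for the projective image of $E\subset\Delta$ under $M_\sigma$. Call $\sigma$ *$C$-distributed* if the lengths $|\sigma(b)|$ have ratios at most $C$. For unimodular $\sigma$ the projective map has Jacobian $|M_\sigma\lambda|^{-r}$. So if $\sigma$ is $C$-distributed,
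$$C^{-r}\,\mathbb P(E)\le\frac{\mathbb P(\sigma E)}{\mathbb P(\sigma\Delta)}\le C^r\,\mathbb P(E). \tag{5}$$
All products that end with a fixed positive substitution are $C$-distributed for a common $C$.

**Kerckhoff's lemma** ([Ke, Corollary 1.7]; see also [CM, Lemma 5.2]). *There are $C,K,c>0$ such that, for every finite path $\gamma$, a proportion at least $c$ of $\gamma\Delta$ follows a $C$-distributed extension $\gamma'$ of $\gamma$ with $|\gamma'|\le K|\gamma|$.*

Let $a$ be the first top letter. During the induction, the right endpoint of $I_a$ remains a top cut point until the domain is exactly $I_a$. Call the path up to that moment a *derivation*.

At each intermediate moment, the original $I_a$ is the union of the first $i$ top intervals, for some $i$. By rational independence, row $a$ of the matrix is then the indicator of these $i$ letters. Thus being a derivation is a property of the path alone. Moreover, the ways of completing an unfinished derivation depend only on the current permutation and on $i$.

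### 3.2 An invariant class of words

For a factor $w$ of a recurrent word, let $L(w)$ and $R(w)$ be the sets of letters that can precede and follow $w$. The extension graph $E(w)$ is the bipartite graph on $L(w)\sqcup R(w)$ with an edge $(b,b')$ whenever $bwb'$ is a factor.

Call a recurrent word containing all letters *$\pi$-dendric* if, for every factor $w$:

- $E(w)$ is a tree;
- $L(w)$ is an interval of the bottom order of $\pi$;
- $R(w)$ is an interval of the top order of $\pi$.

Such a word has complexity $dn+1$. Indeed $p(0)=1$, $p(1)=d+1$, and the second difference of $p$ is a sum of terms $\#\text{edges}-\#\text{vertices}+1=0$.

The coding of an orbit of an irrational exchange with permutation $\pi$ is $\pi$-dendric. To see this, let $I_w$ be the interval of points whose itinerary begins with $w$. Then $E(w)$ is the intersection graph of its two partitions, by the intervals $TI_b$ and by the intervals $I_{wb'}$. These have no common interior cut point, by Keane's theorem, so the graph is a tree.

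Our definition does not require the trees to be planar for the two orders, as they are for interval exchanges. This leaves room for the Arnoux–Rauzy substitutions
$$\zeta_a:\ a\mapsto a,\quad b\mapsto ab\ \ (b\ne a).$$
The proof below follows the analysis of extension graphs under return morphisms by Gheeraert, Lejeune and Leroy [GLL, GL].

**Lemma 2.** *Let $\sigma$ be a derivation from $\pi_1$ to $\pi_2$, or let $\sigma=\zeta_a$ and $\pi_1=\pi_2$. If $u'$ is $\pi_2$-dendric, then $\sigma(u')$ is $\pi_1$-dendric.*

*Proof.* In both cases the words $\sigma(b)$ are distinct, begin with the same letter $a$, and contain no other $a$. Put $W_b=\sigma(b)a$. For each word $s$ not containing $a$, we claim:

1. The letters $b$ such that $W_b$ ends with $sa$ form a bottom interval $I(s)$ of $\pi_2$. The letter preceding this suffix defines a nondecreasing map from $I(s)$ onto a bottom interval of $\pi_1$.
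2. The letters $b$ such that $W_b$ begins with $as$ form a top interval $J(s)$ of $\pi_2$. The letter following this prefix defines a nondecreasing map from $J(s)$ onto a top interval of $\pi_1$.

For $\zeta_a$, both maps are the identity of $A$ if $s$ is empty. Otherwise their domains have at most one element.

For a derivation, let $T'$ be the induced map on $I_a$, with intervals $I'_b$. The points of $I_a$ whose past itinerary ends with $s$ form the interval $T^{|s|}I_{sa}$. This is the union of the $T'I'_b$ with $b\in I(s)$. It is a translate of $I_{sa}$, which the preceding letter subdivides in the bottom order of $\pi_1$. This proves 1. Claim 2 follows in the same way from the subdivision of $I_{as}$.

If a factor $w$ of $\sigma(u')$ does not contain $a$, then $E(w)$ is determined by the words $W_b$. For a derivation it is therefore an extension graph of an exchange with permutation $\pi_1$. For $\zeta_a$ it is a single edge or, for empty $w$, the tree with edges $(a,b)$ and $(b,a)$, $b\in A$. In each case it has the required properties.

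Otherwise write uniquely $w=s\,\sigma(v)\,a\,s'$, where $s,s'$ do not contain $a$. Let $E'$ be the extension tree of $v$ in $u'$, and let $E_0$ be the graph formed by its edges in $I(s)\times J(s')$. Then $E(w)$ is the image of $E_0$ under the maps in 1 and 2.

In $E'$, the neighbours of a right vertex $b'$ form the interval $L(vb')$. Since $E'$ is connected, any two consecutive left vertices have a common neighbour. The same holds for right vertices. Hence the edges in $I(s)\times A$ form a subtree, and so do those in $A\times J(s')$. Their intersection $E_0$ is a tree.

The left vertex set of $E_0$ is a connected union of intervals $L(vb')\cap I(s)$, so it is an interval. Two consecutive left vertices of $E_0$ have a common neighbour in $E_0$, because paths in $E'$ are unique. Again the same holds on the right.

Thus $E(w)$ is obtained from $E_0$ by repeatedly identifying two vertices that have a common neighbour and merging the resulting double edge. Each such operation turns a tree into a tree. Finally, the maps in 1 and 2 send intervals to intervals. ∎

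### 3.3 Blocks of Rauzy induction

Let $\pi_0$ have top order $0,1,\dots,d$ and bottom order $1,\dots,d,0$. Its exchanges are circle rotations. On its Rauzy class, consider the directed graph whose edges are the derivations, and fix $\pi$ in a terminal strongly connected component. Fix a concatenation $\gamma_*$ of derivations from $\pi$ to $\pi$ with positive matrix. To get one, follow any irrational vector until the matrix is positive, and then return to $\pi$.

A *block* is a concatenation of derivations that starts at $\pi$ and ends with the sequence of derivations $\gamma_*$. It is *prime* if no proper initial part is a block. Products of blocks are blocks. Blocks are positive, left proper and uniformly $C$-distributed.

**Lemma 3.** *The simplices $B\Delta$, with $B$ prime, partition $\Delta$ up to a null set, and $\sum_B\mathbb P(B\Delta)\log|B|<\infty$.*

*Proof.* Every finite path from $\pi$ extends to a block in a bounded number of steps: complete the current derivation, return to $\pi$, and follow $\gamma_*$. Combine this with Kerckhoff's lemma and (5). We get $K',c'>0$ such that, given any initial path $\gamma$, a block of size at most $K'|\gamma|$ is completed with conditional probability at least $c'$.

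Apply this at the first times the size exceeds $(4K')^n$, for $n=1,2,\dots$. The probability that no block of size at most $(4K')^{n+1}$ is completed is at most $(1-c')^n$. The simplices have disjoint interiors because no prime block extends another. ∎

**Lemma 4.** *There is $C_1\ge1$ such that $\rho(B,\lambda)\le C_1$ for every block $B$ and every $\lambda\in B\Delta$.*

*Proof.* This is a Denjoy–Koksma estimate. All implied constants are independent of $B$. Fix a path $\gamma_0$ from $\pi_0$ to $\pi$. Put $\sigma=\gamma_0B$, $v_b=\ell(\sigma(b))$ and $h_b=|v_b|$. The $h_b$ are comparable to each other.

Choose an irrational $\lambda'$ with coordinates within a factor $2$ of each other, scaled so that $\lambda^*=M_\sigma\lambda'$ has sum $1$. Fix $b$ and put $h=h_b$. All coordinates of $\lambda'$ are comparable to $1/h$.

The exchange $(\pi_0,\lambda^*)$ is a rotation by some angle $\theta$. The word $\sigma(b)$ codes $h$ consecutive points of an orbit that starts in $[0,|\lambda'|)$ and returns there at time $h$. Hence $\theta=m/h+O(h^{-2})$ for an integer $m$. These $h$ points are $\lambda'_b$-separated, since the levels of a first return tower are disjoint.

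Let $g=\gcd(m,h)$. If $g>1$, the points at times $0$ and $h/g$ are at distance $O(1/(gh))$. So $g=O(1)$. The orbit segment is within $O(1/h)$ of a regular grid of $h/g$ points, each counted $g$ times. Counting visits to each arc gives $v_b=h_b\lambda^*+O(1)$.

Every $\lambda\in\sigma\Delta$ is a convex combination of the vectors $v_j/h_j$, so $\lambda=\lambda^*+O(1/h)$. Thus $v_b=h_b\lambda+O(1)$. Now apply the fixed matrix $M_{\gamma_0}^{-1}$. ∎

### 3.4 The contracting step

Let $\chi(b)=0\,(b+1)$ for $b<d$, and $\chi(d)=0$. Then $\chi^r=\zeta_0\zeta_1\cdots\zeta_d$. The characteristic polynomial of $M_\chi$ is $X^r-X^{r-1}-\dots-1$. We use two classical results about it.

- It is the minimal polynomial of a Pisot number $\beta$ (Brauer [Br]).
- Every $t\in\mathbb Z[\beta^{-1}]\cap[0,1)$ reaches $0$ under iteration of $t\mapsto\beta t\bmod1$ (Frougny–Solomyak [FS, Theorem 2]).

Define a linear form by $\eta(e_b)=\beta^{-1}+\dots+\beta^{-(r-b)}$. Then $\eta(e_0)=1$, $\eta\circ M_\chi=\beta\eta$, and $\eta$ is injective on $\mathbb Z^A$.

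For $\lambda'\in\Delta$, the vector $e_b-\eta(e_b)\lambda'/\eta(\lambda')$ is uniformly bounded and lies in $\ker\eta$, where $M_\chi^n\to0$. So $\rho(\chi^n,\lambda)\to0$ uniformly for $\lambda\in\chi^n\Delta$. Fix a power $\tau$ of $\chi^r$ with positive matrix such that
$$\rho(\tau,\lambda)\le\frac1{2C_1}\qquad(\lambda\in\tau\Delta). \tag{6}$$

**Lemma 5.** *For every $H$, the following holds for all sufficiently large $N$. Let $\lambda'>0$ and let $u'$ be an infinite word with $D(u',\lambda')\le H$. If $q\in\mathbb Z^A$, $\|q\|_{\lambda'}\le1$ and $\eta(q)\ge0$, then $M_\chi^Nq=\ell(p)$ for some prefix $p0$ of $\chi^N(u')$.*

*Proof.* Let $pb$ be the prefix of $u'$ for which the offset $t=\eta(q-\ell(p))$ lies in $[0,\eta(e_b))$. The integer vector $e=q-\ell(p)$ satisfies $\|e\|_{\lambda'}\le H+1$ and $0\le\eta(e)<1$. Since $\lambda'$ and $\eta$ are positive, $e$ lies in a finite set depending only on $H$.

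Replace $(u',q)$ by $(\chi(u'),M_\chi q)$. If $\beta t<1$, the new prefix is $\chi(p)$, the next letter is $0$, and the offset is $\beta t$. Otherwise the new prefix is $\chi(p)0$, the next letter is $b+1$, and the offset is $\beta t-1$.

By [FS], the offset is $0$ after a number of steps bounded in terms of $H$. It then stays $0$, and after one more step the next letter is always $0$. Injectivity of $\eta$ finishes the proof. ∎

### 3.5 Proof of Theorem A

**The algorithm.** By Lemma 3, almost every $\lambda$ determines an infinite sequence of prime blocks $B_1,B_2,\dots$. Each block contains the positive factor $\gamma_*$, which contracts the Hilbert metric. So $\operatorname{diam}(B_1\cdots B_n\Delta)=O(\vartheta^n)$ for a fixed $\vartheta<1$.

Define the *digit* $\sigma(\lambda)$ as follows.

- If $\lambda\in\tau\Delta$, the digit is $\tau$.
- Otherwise it is $B_1\cdots B_n$, where $n$ is least such that $B_1\cdots B_n\Delta$ is disjoint from $\tau\Delta$.

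The simplices of the digits partition $\Delta$ up to a null set. Let $F(\lambda)$ be the normalization of $M_{\sigma(\lambda)}^{-1}\lambda$. Each branch of $F$ maps onto $\Delta$.

We claim that
$$\int\log|\sigma(\lambda)|\,d\mathbb P<\infty. \tag{7}$$
If the digit uses $B_i$, then $B_1\cdots B_{i-1}\Delta$ meets the boundary of $\tau\Delta$. These simplices have total measure $O(\vartheta^i)$. On each of them the mean of $\log|B_i|$ is uniformly bounded, by (5) and Lemma 3. Since $|\cdot|$ is submultiplicative, summing over $i$ gives (7).

For almost every $f$, the digits $\sigma_k=\sigma(F^kf)$ form an expansion of $f$. Let $u=u_f$ be its word. Products of digits end with $\tau$ or $\gamma_*$, so they are uniformly $C$-distributed. By (5), for all measurable $E$,
$$C_2^{-1}\mathbb P(E)\le\mathbb P(F^kf\in E\mid\sigma_0,\dots,\sigma_{k-1})\le C_2\mathbb P(E). \tag{8}$$

**Complexity.** Let $v$ code an irrational exchange with permutation $\pi$. By Lemma 2, $\sigma_{[0,k)}(v)$ is $\pi$-dendric. Once the $k$-tiles have a common prefix of length $n$, this word and $u$ have the same factors of length at most $n$. So $u$ is $\pi$-dendric and has complexity $dn+1$.

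**Balance.** Let $N_k$ count the digits equal to $\tau$ among the first $k$. By (8) and comparison with independent trials, $\liminf N_k/k>0$ almost surely. Each maximal run of other digits is a single block. So Lemma 4, (6) and (2) give
$$\rho(\sigma_{[0,k)},f)\le C_1^{N_k+1}(2C_1)^{-N_k}=C_12^{-N_k}. \tag{9}$$
By (7), (8) and Borel–Cantelli, $\log|\sigma_k|=o(k)$ almost surely. Since $D(\sigma_k,\cdot)\le|\sigma_k|$, (3) gives $D(u_f,f)<\infty$ almost surely.

The map $F$ has full branches, shrinking cylinders and bounded distortion. It therefore has an ergodic invariant probability whose density is bounded above and below (Rényi's theorem). The cocycle is log-integrable by (7). By (9), the transpose of $M_{[0,k)}$ contracts the hyperplane $f^\perp$ exponentially. So the second Lyapunov exponent is negative.

**Natural coding.** Choose $H$ with $\mathbb P(D(u_\lambda,\lambda)\le H)>0$. Choose $j$ so that Lemma 5 applies to $\chi^N=\tau^j$. Let $E$ be the image of $\{\lambda:D(u_\lambda,\lambda)\le H\}$ under $\tau^j$, so that $\mathbb P(E)>0$. By (8) and Lévy's zero–one law, almost surely $F^kf\in E$ for infinitely many $k$.

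For such $k$ we have $u^{(k)}=\chi^N(u^{(k+j)})$ and $D(u^{(k+j)},\lambda^{(k+j)})\le H$. Put
$$Q=\{x_{k+j}(v):\|v\|_1<1\}.$$
If $x_k(q)\in Q$, then $q'=M_\chi^{-N}q$ satisfies $\|q'\|_{\lambda^{(k+j)}}<1$ by (4). Also $\eta(q')\ge0$ once $|M_{[0,k)}q|$ is large. So Lemma 5 gives $(*)$ with $a=0$. By (4),
$$\operatorname{vol}Q\ \ge\ \frac{2^d}{d!}\max_b\lambda_b^{(k+j)}\ \ge\ \frac{2^d}{d!\,r\max_bh_b^{(k+j)}}\ \ge\ \frac c{h_0^{(k)}},$$
because $j$ is fixed and $\sigma_{[0,k)}$ is $C$-distributed. Proposition 1 applies. ∎

**Proof of Corollary D.** Take $N$ above so large that each $\chi^{N-1}(b)$ contains every letter twice. Then, for the same $k$, every two-letter factor of $u^{(k)}$ occurs in each $\chi^N(b)$. So every factor of $u$ of length $n=\min_bh_b^{(k)}$ occurs in every $(k+j)$-tile, and has frequency at least $c/n$. This holds for infinitely many $n$, which is Boshernitzan's condition.

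By Damanik–Lenz [DL, Theorem 2], on a minimal subshift with this condition, every aperiodic potential given by a locally constant function has Cantor spectrum of measure zero.

Given a continuous $g_0$ on $\mathbb T^d$, approximate $g_0\circ\bar\varphi$ uniformly by a nonconstant locally constant function on $X$. Its potential is aperiodic, since the translation is totally ergodic. Transfer the function to $\mathbb T^d$ by (N2). On the remaining null set, use any finitely valued approximation of $g_0$. ∎

## 4. Linear complexity for every translation

In this section constants depend only on the size of the alphabet, unless stated otherwise.

### 4.1 A form of linear complexity stable under substitution

For a finite or infinite word $w$, let $\kappa(w)\in[0,\infty]$ be the least constant with the following property. For every nonerasing morphism $\psi$ into any free monoid and every $n\ge1$, at most $\kappa(w)n$ factors of length $n$ of $\psi(w)$ are not factors of the image of a letter. Put $\kappa(\sigma)=\sum_b\kappa(\sigma(b))$.

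Passing to a factor does not increase $\kappa$. The definition also gives directly
$$p_w(n)\le(\kappa(w)+r)n,\quad \kappa(b^m)\le1,\quad\kappa(vw)\le\kappa(v)+\kappa(w)+1,\quad\kappa(\sigma(w))\le\kappa(\sigma)+\kappa(w). \tag{10}$$

**Lemma 6.**

*(a) If $u^{(k)}=\sigma_k(u^{(k+1)})$ for all $k$, with $\sigma_k$ positive and $\kappa(\sigma_k)\le C$, then $\kappa(u^{(0)})\le2C+r^2$.*

*(b) Number the occurrences of each letter in a finite word $w$ by $1,2,\dots$. For each letter keep only the occurrences in one chosen residue class modulo $K$, and call the resulting word $\bar w$. Then $\kappa(\bar w)\le C(r,K)(\kappa(w)+1)$.*

*Proof.* Fix $\psi$ and $n$.

(a) Let $\psi_k=\psi\sigma_{[0,k)}$, and let $\mathcal F_k$ be the set of factors of length $n$ of the words $\psi_k(b)$. Then $\#(\mathcal F_{k+1}\setminus\mathcal F_k)\le Cn$. Take the least $k$ such that all $|\psi_k(b)|\ge n$. If $k\ge2$, some $\psi_{k-1}(b)$ is shorter than $n$ and contains every $\psi_{k-2}(b')$, so $\mathcal F_{k-2}$ is empty. In all cases, $\#(\mathcal F_k\setminus\mathcal F_0)\le2Cn$. A factor of $\psi(u^{(0)})$ of length $n$ outside $\mathcal F_k$ crosses the junction of some $\psi_k(b)\psi_k(b')$. There are at most $r^2n$ of these.

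(b) Let $\psi'(b)$ be a word of length $\min(|\psi(b)|,n)$, with all letters in all the $\psi'(b)$ distinct. Consider an occurrence in $\psi(\bar w)$ of a word $z$ of length $n$ that is not inside the image of one letter. It consists of the last $i\le|\psi'(b)|$ letters of some $\psi(b)$, a word $\psi(v)$, and a prefix of some $\psi(b')$.

The factor $bvb'$ of $\bar w$ comes from a factor $bv'b'$ of $w$ with $|v'|_j\le K(|v|_j+1)$ for every letter $j$. Hence
$$|\psi'(bv'b')|\le m:=(K(r+1)+2)n .$$
Read $m$ letters of $\psi'(w)$, starting with the last $i$ letters of this $\psi'(b)$, and stop early if the word ends. There are at most $(\kappa(w)+1)m$ possible results. The result determines $z$ once we know the letter counts modulo $K$ before this $b$. So there are at most $K^r(\kappa(w)+1)m$ words $z$. ∎

### 4.2 Contraction in a bounded number of moves

A *frame* for a vector $f$ is a basis $v_1,\dots,v_r$ in which the coordinates of $f$ are positive and rationally independent. A *move* replaces one $v_j$ by $v_j+\sum_{i\ne j}n_iv_i$, with $n_i\in\mathbb N$, provided the result is again a frame.

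The next induction is in the spirit of Ferguson and Forcade [FF]. What matters is that it preserves positivity and that its bounds do not depend on $f$.

**Lemma 7.** *For $r\ge1$ and $\varepsilon>0$ there are $N$ and $C$ with the following property. Let $(v_i)$ be a frame for $f$, and let $\|\cdot\|$ be a seminorm with $\|f\|=0$ and all $\|v_i\|\le1$. Then there is a sequence of at most $N$ moves such that:*

- *all vectors along the way have seminorm at most $C$;*
- *the final vectors have seminorm at most $\varepsilon$;*
- *each final vector has strictly positive coordinates in the initial frame.*

*Proof.* For $r=1$ we have $\|v_1\|=0$, and no move is needed. Let $r\ge2$ and assume the lemma for $r-1$. By rescaling and repeating, it suffices to treat $\varepsilon=3/4$. Put $\delta=1/20$.

*A phase with pivot $s$.* Suppose $f=\sum\lambda_iv_i$ and all $\|v_i\|\le2$. Define a linear form $z$ by
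$$z(v_s)=-1,\qquad z(v_j)=\lambda_s\Big/\sum_{i\ne s}\lambda_i\quad(j\ne s).$$
Then $z(f)=0$. The formula $\|v\|'=\|v+z(v)v_s\|$ defines a seminorm on the quotient by $\mathbb Rv_s$, which vanishes on the class of $f$. The classes of the $v_j$, $j\ne s$, are a frame for that class. Since $\lambda_s\|v_s\|\le2\sum_{i\ne s}\lambda_i$, we have $\|v_j\|'\le4$.

Keep $z$ fixed. First add to each $v_j$, $j\ne s$, the nonnegative integer multiple of $v_s$ that brings $z(v_j)$ into $(0,1]$. Then carry out the moves, given by the induction hypothesis, that reduce $\|\cdot\|'$ to at most $\delta$ in the quotient. In each of them, include the nonnegative integer multiple of $v_s$ that brings $z$ back into $(0,1]$.

These are legitimate moves. The coordinates $\lambda_j$, $j\ne s$, are those in the quotient, and $z(f)=0$ gives $\lambda_s=\sum_{j\ne s}\lambda_jz(v_j)>0$. Their number is bounded. The seminorms stay bounded, because $\|v\|\le\|v\|'+\|v_s\|$ when $0<z(v)\le1$. At the end, $v_s$ is unchanged and, for $j\ne s$,
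$$\|v_j+z_jv_s\|\le\delta\ \text{ with }0<z_j\le1,\qquad\text{hence}\quad\|v_j\|\le\|v_s\|+\delta. \tag{11}$$
Also, each new $v_j$, $j\ne s$, involves every old $v_i$, $i\ne s$, with a positive coefficient.

*Five phases.* Run a phase with pivot $1$. By (11), $\|v_2\|\le z_2+\delta$ and $\|v_1+v_2\|\le1-z_2+\delta$. So one of these two vectors has seminorm at most $\frac12+\delta$. If it is $v_1+v_2$, put it in the frame by one move, replacing whichever of $v_1,v_2$ carries the smaller coordinate of $f$.

Run a phase with this short vector as pivot. Then run three more phases, with pivots $1,2,1$. By (11), all seminorms are now at most $\frac12+5\delta=\frac34$.

The last three phases have a positive product. For $r\ge3$, after the first two of them every vector except possibly $v_2$ has full support, and the third gives $v_2$ full support. For $r=2$, each phase leaves its pivot with the smaller coordinate. So the last two phases are nontrivial moves in opposite directions. ∎

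### 4.3 Uniformly balanced words of linear complexity

**Proposition 8.** *On an alphabet of any size $r$ there is a constant $\Gamma_r\ge1$ such that:*

*(a) every nonzero $q\in\mathbb N^r$ is the Parikh vector of a word $w$ with $D(w,q)\le\Gamma_r$ and $\kappa(w)\le\Gamma_r$;*

*(b) if $r\ge2$, for every irrational $\lambda$ there is an infinite word $u$ with $D(u,\lambda)\le\Gamma_r$ and $\kappa(u)\le\Gamma_r$.*

*Proof.* For $r=1$, (a) follows from (10). Assume (a) for $r-1$.

To prove (b), apply Lemma 7 to the standard frame for $\lambda$, with the seminorm $\|\cdot\|_\lambda$ and $\varepsilon=1/2$. The coefficient vector $n$ of a move on $v_j$ is supported on $r-1$ letters. Realize each nontrivial move by the substitution $\mu:j\mapsto jw$ that fixes the other letters, where $w$ is given by (a) for $n$.

Let $\sigma=\mu_1\cdots\mu_m$ be the product, where $m\le N$. It is positive, $M_\sigma^{-1}\lambda$ is irrational, and $\rho(\sigma,\lambda)\le1/2$. By (10), $\kappa(\sigma)$ is bounded.

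To bound $D(\sigma,\lambda)$, let $M$ be the matrix of $\mu_1\cdots\mu_{i-1}$, whose columns form the current frame. By (1), a prefix $p$ of an image of $\mu_i$ has Parikh vector $0$, $e_b$, or $e_j+tn+e$ with $0\le t\le1$ and $\|e\|_1\le2\Gamma_{r-1}$. The vector $M(e_j+tn)$ is a convex combination of the old and the new $v_j$. Hence
$$\|M\ell(p)\|_\lambda\le C(1+2\Gamma_{r-1}).$$
Each move increases $D(\mu_1\cdots\mu_i,\lambda)$ by at most this amount. So $D(\sigma,\lambda)$ is bounded.

Repeat with $M_\sigma^{-1}\lambda$ to obtain $\sigma_0,\sigma_1,\dots$. Each $\sigma_k(b)$ begins with $b$, so $u=\lim\sigma_{[0,k)}(b)$ exists for a fixed letter $b$. By (2) and Lemma 6(a), both $D(u,\lambda)$ and $\kappa(u)$ are at most a constant $C'$.

To prove (a), choose an irrational $\lambda$ with $|\lambda|=|q|$ and $\|\lambda-q\|_1\le1$, and take $u$ as above. By (1), every prefix $p$ of $u$ with $|p|\le|q|$ satisfies $\|\ell(p)-|p|q/|q|\|_1\le2C'+1$. Take the prefix of length $|q|$, delete its surplus letters and append the missing ones. This makes at most $2C'+1$ changes. So $D$ stays bounded, and so does $\kappa$ by (10). ∎

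### 4.4 Proof of Theorem C

Approximate $f$ by irrational vectors and take a limit of the words in Proposition 8(b). We get a word $U$ of discrepancy at most $C$ with $p_U(n)\le Cn$. Choose an integer $K\ge2C/\varepsilon$ and put $g_n=\ell(U_0\cdots U_{Kn-1})/K$. Then $\|g_n-nf\|_\infty\le\varepsilon/2$.

Let $\Sigma$ be the finite set of $s\in K^{-1}\mathbb Z^A$ with $\|s\|_\infty\le1-\frac1{2d}+\frac\varepsilon2$. Call $u\in A^{\mathbb N}$ *admissible* if the sequence
$$s_0=0,\qquad s_{n+1}=s_n+e_{u_n}-(g_{n+1}-g_n)$$
stays in $\Sigma$. Admissible words have discrepancy at most $1-\frac1{2d}+\varepsilon$. The words of Meijer and Tijdeman are admissible.

Let $V_n\subset\Sigma$ be the set of states from which, starting at time $n$, some choice of letters stays in $\Sigma$ forever. Then $0\in V_0$. Define $u$ by always choosing the least letter for which $s_{n+1}\in V_{n+1}$.

The set $V_n$ is determined by $V_{n+1}$ and $g_{n+1}-g_n$. Hence $u_m\cdots u_{m+n-1}$ is determined by $s_m$, by $V_{m+n}$, and by the factor of $U$ of length $Kn$ at position $Km$. Therefore
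$$p_u(n)\le\#\Sigma\cdot2^{\#\Sigma}\cdot CKn .$$
Finally, the balance constant is an integer at most four times the discrepancy. So discrepancy below $1$ implies 3-balance. ∎

### 4.5 Proof of Theorem B

Put $\Gamma=\Gamma_r$ and $\varepsilon=1/(16(r+2))$, and fix an integer $K\ge8\Gamma$. We construct an expansion of the irrational vector $f$, together with letters $a_k$ such that
$$\lambda_{a_k}^{(k)}=\max_b\lambda_b^{(k)},\qquad\lambda_{a_k}^{(k)}h_{a_k}^{(k)}\ge1/r. \tag{12}$$
For $k=0$, take the most frequent letter. At stage $k$, write $\lambda=\lambda^{(k)}$ and $a=a_k$.

**The matrix.** Lemma 7 gives a frame $(v_b)$ for $\lambda$ that is a basis of $\mathbb Z^A$, consists of positive vectors, and has $\|v_b\|_\lambda\le\varepsilon/d$. Write $\lambda=\sum\lambda'_bv_b$. Choose $b$ with $\lambda'_b|M_{[0,k)}v_b|\ge1/r$, and make the further move
$$v_b\ \leftarrow\ v_b+\sum_{j\ne b}\lfloor\lambda'_j/\lambda'_b\rfloor v_j .$$
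The coordinate $\lambda'_b$ is unchanged and is now the largest. Since $\|\lambda\|_\lambda=0$, the new $v_b$ satisfies $\|v_b\|_\lambda\le\sum_{j\ne b}\|v_j\|_\lambda\le\varepsilon$. Take this frame as the columns of $M_{\sigma_k}$, and put $a_{k+1}=b$. Then (12) holds at stage $k+1$.

**The words.** Put $L_j(v)=v_j-v_a\lambda_j/\lambda_a$ for $j\ne a$. Let $q$ be a column of the matrix. By (1), $|L_j(q)|\le\varepsilon$. Since $q$ is integral, $q_a$ is a largest coordinate of $q$.

Take a word $w$ with Parikh vector $Kq$ from Proposition 8(a). By (1), its prefixes satisfy
$$\big||p|_j-|p|_a\,q_j/q_a\big|\le\Gamma. \tag{13}$$
Keep the occurrences of $a$ numbered $1$ modulo $K$, and the occurrences of every other letter numbered $0$ modulo $K$. The resulting word $\bar w$ has Parikh vector $q$. It begins with $a$, by (13) and $K>\Gamma$. These words, one for each column, define the left proper substitution $\sigma_k$.

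**Complexity and balance.** Lemma 6(b) bounds $\kappa(\sigma_k)$ uniformly. So Lemma 6(a) and (10) give $p_u(n)\le C_dn$.

A prefix $\bar p$ of $\bar w$ comes from a prefix $p$ of $w$ with $\|\ell(\bar p)-\ell(p)/K\|_1\le r$. By (1), $\ell(p)/K$ is within $2\Gamma/K$ of the segment $[0,q]$. Hence
$$D(\sigma_k,\lambda)\le r+2\Gamma/K+\varepsilon\le r+1 .$$
As $\rho(\sigma_k,\lambda)\le\varepsilon$, (2) and (3) give $D(u^{(k)},\lambda^{(k)})\le2(r+1)$ for every $k$.

**Natural coding.** Let $\bar pa$ be a prefix of $\bar w$, with $|\bar p|_a=i\le q_a$. It comes from a prefix $pa$ of $w$ with $|p|_a=Ki$ and $|\bar p|_j=\lfloor|p|_j/K\rfloor$ for $j\ne a$. By (13),
$$-1-\tfrac18\ \le\ |\bar p|_j-i\,q_j/q_a\ \le\ \tfrac18 .$$
The middle expression differs from $L_j(\ell(\bar p))$ by at most $\varepsilon$.

Every prefix of $u^{(k)}$ that is followed by $a$ has the form $\sigma_k(p')\bar p$, with $p'$ a prefix of $u^{(k+1)}$ and $\bar p$ as above. We have $|L_j(\ell(\sigma_k(p')))|\le2\varepsilon(r+1)$. Since $\varepsilon(2r+3)\le\frac18$, it follows that
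$$-\tfrac54\le L_j(\ell(p))\le\tfrac14\qquad\text{for every prefix }pa\text{ of }u^{(k)}\text{ and every }j\ne a. \tag{14}$$

Let
$$Q=\Big\{\sum_{j\ne a}t_j\,x_k(e_j):\ -\tfrac34<t_j<-\tfrac14\Big\}.$$
By (4) and (12), $h_a^{(k)}\operatorname{vol}Q\ge2^{-d}/r$.

Suppose $q\in\mathbb Z^A$ and $x_k(q)\in Q$. Since $x_k(q)=\sum_{j\ne a}L_j(q)x_k(e_j)$, we have $-\frac34<L_j(q)<-\frac14$ for all $j\ne a$. If $|M_{[0,k)}q|$ is large, then $q_a\ge0$. Let $pa$ be the prefix of $u^{(k)}$ with $|p|_a=q_a$. By (14), each integer $|p|_j-q_j=L_j(\ell(p))-L_j(q)$ lies in $(-1,1)$. So $\ell(p)=q$.

Thus $(*)$ holds at every level, and Proposition 1 proves Theorem B. ∎

## 5. What remains open

The constant $C_d$ given by our proof grows quickly with $d$. We do not know whether complexity exactly $dn+1$ is attainable for every minimal translation, even for $d=2$.
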